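\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}

\title[The fourth moment weighted by the root number]{The fourth moment of Dirichlet $L$-functions weighted by the root number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a large prime. The mean value of $L(1/2,\chi)^3L(1/2,\bar\chi)$ over the primitive characters modulo $q$ is shown to be $\frac16(\log q)^3+O((\log q)^{11/4+\varepsilon})$. The main ingredient is an improvement of the Plancherel bound for bilinear forms with hyper-Kloosterman sums $\Kl_k(mn;q)$, $k\geq 3$, for lengths as large as $q^{1-o(1)}$.
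\end{abstract}

\maketitle

\section{Introduction}

Mean values of products of two or three Dirichlet $L$-functions to a prime modulus $q$ have been evaluated in many configurations, see e.g.\ \cite{Za} and \cite[Section 1]{FKMS}. With four factors the conductor is the fourth power of the size of the family, and the position of the complex conjugates becomes decisive. If two factors are conjugated, Heath-Brown \cite{HB} proved
\begin{equation}\label{fourth}
\frac{1}{q-2}\sum_{\chi\neq\chi_0}|L(1/2,\chi)|^4\sim\frac{1}{2\pi^2}(\log q)^4,
\end{equation}
and Young \cite{Yo} obtained the lower order terms with a power saving, see also \cite{BFKMM}. In this case the root numbers
$$w=w(\chi)=\frac{i^{-\mathfrak a}}{\sqrt q}\sum_{x\,(\mathrm{mod}\,q)}\chi(x)e\Big(\frac xq\Big),\qquad \chi(-1)=(-1)^{\mathfrak a},\quad \mathfrak a\in\{0,1\},$$
cancel in the functional equation.

This paper treats the case where only one factor is conjugated, so that they do not cancel. We have
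\begin{equation}\label{shapes}
L(1/2,\chi)^3L(1/2,\bar\chi)=w\,|L(1/2,\chi)|^4=\bar w\,L(1/2,\chi)^4.
\end{equation}
The mean value is therefore the first Fourier coefficient of the distribution of root numbers under the weight $|L(1/2,\chi)|^4$. The interplay of root numbers and central values is studied in \cite{Ho,BV}. Mean values of degree four with an extra average over the modulus appear in \cite{RY}, and cuspidal relatives of \eqref{shapes} in \cite{LLL}. For an individual prime we know of no earlier asymptotic formula for \eqref{shapes}, while \eqref{fourth} gives the upper bound $O((\log q)^4)$. We prove the following.

\begin{theorem}\label{thm1}
Let $q$ be an odd prime, $\mathfrak a\in\{0,1\}$ and $\varepsilon>0$. Then
$$\frac{2}{q-1}\sum_{\substack{\chi\neq\chi_0\\ \chi(-1)=(-1)^{\mathfrak a}}}L(1/2,\chi)^3L(1/2,\bar\chi)=\frac16(\log q)^3+O_\varepsilon\big((\log q)^{11/4+\varepsilon}\big).$$
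\end{theorem}

In particular, the weighted mean of the root number tends to zero, with a positive bias asymptotic to $\pi^2/(3\log q)$.

The obstacle is a bilinear form in the hyper-Kloosterman sums
$$\Kl_k(y)=\Kl_k(y;q)=q^{(1-k)/2}\sum_{\substack{x_1,\ldots,x_k\in\F_q^\times\\ x_1\cdots x_k=y}}e\Big(\frac{x_1+\ldots+x_k}{q}\Big)$$
with $k=3$, in which both variables can be as long as $q$. For $M,N<q$ and $c\in\F_q^\times$, Plancherel's formula on $\F_q^\times$ gives
\begin{equation}\label{planch}
\Big|\sum_{m\leq M}\sum_{n\leq N}\alpha_m\beta_n\Kl_k(cmn)\Big|\leq q^{1/2}\|\alpha\|\|\beta\|,
\end{equation}
and this just fails to be sufficient. The P\'olya--Vinogradov method \cite[Theorem 1.17]{FKM} and the deep estimates of \cite{KMS,FKMS} are stronger for shorter variables, but they do not improve on \eqref{planch} when $M,N\geq q^{5/8}$. For $k=2$, Shkredov \cite{Sh} saves a power for all $M,N\leq q^{1-\varepsilon}$ by means of expansion in ${\rm SL}_2(\F_q)$; see \cite{Pa,BP} for later developments. That connection with ${\rm SL}_2$ is special to $k=2$. Our second result covers all larger $k$.

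\begin{theorem}\label{thm2}
Let $k\geq3$, let $q$ be an odd prime, $c\in\F_q^\times$ and $1\leq M,N<q$. For arbitrary complex numbers $\alpha_m,\beta_n$ we have
$$\sum_{m\leq M}\sum_{n\leq N}\alpha_m\beta_n\Kl_k(cmn)\ll_k q^{1/2}\|\alpha\|\|\beta\|\exp\Big(-\frac{\log(q/M)\log(q/N)}{700\log q\,\log\log q}\Big).$$
\end{theorem}

To prove Theorem \ref{thm2}, we majorize the two intervals by Fej\'er kernels and take a high moment of the singular values, as is done for $k=2$ in \cite{Sh,Pa}. This leads to complete exponential sums in many variables. For $k\geq 3$ they turn out to be non-degenerate for \emph{all} non-zero values of the frequencies, so that only few singular values can be large. We then amplify by the divisors of a suitable integer, which turns one large singular value into many. Playing a trace bound against a multiplicity bound goes back to Sarnak and Xue \cite{SX}, and amplification of bilinear forms to Duke, Friedlander and Iwaniec \cite{DFI}. The range where Theorem \ref{thm2} gives no saving is thin, but Cauchy's inequality there would still exceed the main term. We treat it by first removing the major arcs from the divisor function.

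The saving in Theorem \ref{thm2} is limited by the maximal order of the divisor function and is not a power of $q$. Likewise, the method does not reach the lower order terms in Theorem \ref{thm1}.

\medskip

\emph{Notation.} We assume throughout that $q$ is sufficiently large, since both theorems are trivial otherwise, and write
$$\LL=\log q,\qquad \ell=\log\log q.$$
The letter $B$ denotes an arbitrarily large constant on which implied constants may depend. We write $\|\alpha\|$ for the $\ell^2$-norm of a sequence, $\langle\theta\rangle$ for the distance from $\theta$ to $\mathbb Z$, and $\|f\|_p=(q^{-1}\sum_{x}|f(x)|^p)^{1/p}$ for a function $f$ on $\F_q^\times$.

\section{$L$-functions}

\subsection{Averages over characters}
We fix $\mathfrak a$ and denote by $\E$ the operator $\frac{2}{q-1}\sum_\chi$ appearing in Theorem \ref{thm1}. All characters in this section are non-principal of parity $\mathfrak a$. For $q\nmid y$ and $k\geq1$, orthogonality gives
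\begin{align}
\E\,\chi(y)&=\delta_{y\equiv1}+(-1)^{\mathfrak a}\delta_{y\equiv-1}+O(q^{-1}),\label{orth0}\\
\E\,w^k\bar\chi(y)&=i^{-k\mathfrak a}q^{-1/2}\big(\Kl_k(y)+(-1)^{\mathfrak a}\Kl_k(-y)\big)+O(q^{-1-k/2}),\label{orthk}
\end{align}
where $\Kl_1(y)=e(y/q)$. Combining orthogonality with Cauchy's inequality in each residue class, we also have
\begin{equation}\label{mvt}
\E\,\Big|\sum_n c_n\chi(n)\Big|^2\ll\sum_n|c_n|^2(1+n/q)^2.
\end{equation}

\subsection{Approximate functional equations}
Let
$$g(s)=\pi^{-s/2}\frac{\Gamma(\frac14+\frac{\mathfrak a+s}{2})}{\Gamma(\frac14+\frac{\mathfrak a}{2})},\qquad \xi(s,\chi)=q^{s/2}g(s)L(1/2+s,\chi).$$
Then $\xi$ is entire, decays rapidly in vertical strips and satisfies $\xi(s,\chi)=w\,\xi(-s,\bar\chi)$. We put
$$V(y)=\int_{(1)}g(s)^2y^{-s}\frac{ds}{2\pi i s},\qquad U(y,t)=\int_{(1)}\int_{(2)}g(z-s)g(z+s)y^{-z}t^{-s}\frac{dz}{2\pi i z}\frac{ds}{2\pi i s}.$$
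The function $V$ is real, and contour shifts show
\begin{equation}\label{V}
V(y)=1+O(y^{1/3}),\qquad y^jV^{(j)}(y)\ll_j(1+y)^{-B}.
\end{equation}
In the definition of $U$ we may take any lines with $\Re s,\Re z>0$ and $\Re(z-s)>-1/2$. Choosing $\Re s=1/\LL$ and $\Re z\in\{1/\LL,B+1\}$, respectively $\Re s=1/4$ and $\Re z=1/\LL$, we obtain
\begin{equation}\label{U}
U\Big(\frac{ab}{q},\frac ba\Big)\ll\ell^2\Big(1+\frac{ab}{q}\Big)^{-B}\quad(a,b\in\mathbb N),\qquad U(y,t)\ll\ell\,y^{-1/\LL}t^{-1/4}.
\end{equation}
We abbreviate $L=L(1/2,\chi)$ and define
$$A=\int_{(1)}\xi(s,\chi)^2\frac{ds}{2\pi i s}=\sum_n\frac{\tau(n)\chi(n)}{\sqrt n}V\Big(\frac nq\Big).$$

\begin{lemma}\label{lem1}
We have $L^2=A+w^2\bar A$ and
\begin{equation}\label{afe}
|L|^2=2\sum_{a,b}\frac{\chi(a)\bar\chi(b)}{\sqrt{ab}}V\Big(\frac{ab}{q}\Big),\qquad w\bar A=2\sum_{a,b}\frac{\chi(a)\bar\chi(b)}{\sqrt{ab}}U\Big(\frac{ab}{q},\frac ba\Big).
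\end{equation}
\end{lemma}

\textbf{Proof.} The first claim follows on moving the contour in the definition of $A$ to $\Re s=-1$. For every $s$ the function $z\mapsto\xi(z-s,\chi)\xi(z+s,\bar\chi)$ is even, whence
$$w\,\xi(s,\bar\chi)^2=\xi(-s,\chi)\xi(s,\bar\chi)=2\int_{(2)}\xi(z-s,\chi)\xi(z+s,\bar\chi)\frac{dz}{2\pi i z}.$$
We either put $s=0$ or integrate against $ds/(2\pi i s)$ over $\Re s=1$. Expanding the Dirichlet series gives \eqref{afe}. \hfill$\square$

\subsection{Decomposition of the moment}
Let $\phi\geq0$ be smooth and supported in $[1/2,2]$ with $\sum_N\phi(y/N)=1$ for $y\geq1$, where $N$ runs through $1,2,4,\ldots$ We write $A=\sum_NA_N$ with
$$A_N=\sum_n\frac{\tau(n)\chi(n)}{\sqrt n}W_N\Big(\frac nN\Big),\qquad W_N(y)=\phi(y)V\Big(\frac{Ny}{q}\Big),$$
so that $W_N^{(j)}\ll_j(1+N/q)^{-B}$. We group these pieces by their logarithmic distance from $q$. For $i\geq 0$ let $h_i=2^i\ell^3$ and put
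$$\mathcal N_0=\{N:\log(q/N)\leq h_0\},\qquad\mathcal N_i=\{N:h_{i-1}<\log(q/N)\leq h_i\}\quad(i\geq1).$$
Only the $O(\ell)$ indices with $h_i\leq2\LL$ occur. By \eqref{mvt}, the sums $A^{(i)}=\sum_{N\in\mathcal N_i}A_N$ satisfy
\begin{equation}\label{Ai}
\E\,|A^{(i)}|^2\ll\LL^3h_i.
\end{equation}
Let $A^*=A-A^{(0)}$. Lemma \ref{lem1} gives $\bar wL^4=\bar wA^2+2wA\bar A+w^3\bar A^2$ and $|L|^2=\bar wL^2=\bar wA+w\bar A$. In view of \eqref{shapes}, the mean value in Theorem \ref{thm1} equals
\begin{equation}\label{basic}
\Sigma_1+\Sigma_2+\Sigma_3,
\end{equation}
where
$$\Sigma_1=\E\,A^*\big(|L|^2+w\bar A\big),\qquad\Sigma_2=\E\,A^{(0)}\big(\bar wA+2w\bar A\big),\qquad\Sigma_3=\E\,w^3\bar A^2.$$

\section{Kloosterman sums}

Let $f=\sum_vc_vt^v$ be a Laurent polynomial over $\F_q$ in $t_1,\ldots,t_d$, and let $\Delta\subseteq\mathbb R^d$ be the convex hull of the origin and the exponents $v$ with $c_v\neq0$. One calls $f$ \emph{non-degenerate} if for each face $\Phi$ of $\Delta$ not containing the origin the polynomial $\sum_{v\in\Phi}c_vt^v$ has no critical point in $(\overline{\F}_q^{\times})^d$. The following estimate is due to Adolphson and Sperber \cite{AS}. In every characteristic it follows from \cite[Theorem 1.3]{DL} and Deligne's bound for the weights \cite{De}.

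\begin{lemma}\label{lem2}
If $f$ is non-degenerate and $\dim\Delta=d$, then
$$\Big|\sum_{t\in(\F_q^\times)^d}e\Big(\frac{f(t)}{q}\Big)\Big|\leq d!\,\mathrm{vol}(\Delta)\,q^{d/2}.$$
\end{lemma}

We now fix $k\geq3$ and $c\in\F_q^\times$, and consider the matrix
$$\mathcal K(x,y)=q^{-1/2}\Kl_k(cxy),\qquad x,y\in\F_q^\times.$$
It maps a character $\chi$ to $(G(\chi)/\sqrt q)^k\bar\chi(c)\bar\chi$, where $G(\chi)$ is the Gauss sum. Hence $\mathcal K$ has norm at most $1$, and
\begin{equation}\label{defU}
\mathcal U(x,y)=\mathcal K(x,y)+\frac{1-(-1)^kq^{-k/2}}{q-1}
\end{equation}
is unitary. The difference $\mathcal U-\mathcal K$ has rank one and norm at most $2$.

Let $\mathcal D_a$ be the diagonal matrix with entries $e(ax/q)$. Let $\Gamma=\F_q*\F_q$ be the free product of two copies of the additive group, whose elements we write as $[a]_1$ and $[b]_2$. Then
$$\pi([a]_1)=\mathcal D_a,\qquad\pi([b]_2)=\mathcal U\mathcal D_b\,\mathcal U^*$$
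defines a unitary representation of $\Gamma$. The length of $\gamma\in\Gamma$ is the number of letters in its reduced form.

\begin{lemma}\label{lem3}
There is a constant $C$, depending only on $k$, such that $|\tr\pi(\gamma)|\leq C^j$ for all $j\geq 1$ and all $\gamma\neq1$ of length at most $2j$.
\end{lemma}

It is essential that the identity is the only exception, because we shall average over frequencies in very short ranges, where an exceptional subvariety of bounded codimension would be fatal.

\medskip

\textbf{Proof.} We may conjugate $\gamma$ to a cyclically reduced word. If this is a single letter, the trace is $-1$. Otherwise, after decreasing $j$, we may assume $\gamma=[a_1]_1[a_2]_2\cdots[a_{2j-1}]_1[a_{2j}]_2$ with all $a_i\neq0$. We replace the $2j$ factors $\mathcal U,\mathcal U^*$ one at a time by $\mathcal K,\mathcal K^*$. Each step changes the trace by at most $2$. Since $\overline{\Kl_k(y)}=\Kl_k((-1)^ky)$, the new trace equals
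$$q^{-j}\sum_{x_1,\ldots,x_{2j}\in\F_q^\times}\prod_{i=1}^{2j}e\Big(\frac{a_ix_i}{q}\Big)\Kl_k(c_ix_ix_{i+1})=q^{-d/2}\sum_{t\in(\F_q^\times)^d}e\Big(\frac{f(t)}{q}\Big),$$
where indices are taken modulo $2j$, $c_i\in\{\pm c\}$, $d=2jk$ and
$$f=\sum_{i=1}^{2j}\Big(a_ix_i+y_{i,1}+\ldots+y_{i,k-1}+\frac{c_ix_ix_{i+1}}{y_{i,1}\cdots y_{i,k-1}}\Big).$$
Let $u_i,v_{i,1},\ldots,v_{i,k}\in\mathbb Z^d$ be the exponents of the $k+1$ monomials in the $i$-th bracket. The $u_i$ and the $v_{i,l}$ with $l<k$ form the standard basis. Thus $\dim\Delta=d$, and over any field the linear relations between the exponents are spanned by
\begin{equation}\label{rel}
v_{i,1}+\ldots+v_{i,k}-u_i-u_{i+1}=0,\qquad1\leq i\leq2j.
\end{equation}
In particular, every non-trivial relation involves all of $v_{i,1},\ldots,v_{i,k}$ for some $i$.

Let $\Phi$ be a face not containing the origin. There is a real linear form $\lambda$ with $\lambda\leq1$ on $\Delta$ and $\lambda=1$ on $\Phi$. A critical point $t$ of the face polynomial yields a non-trivial relation $\sum_{v\in\Phi}c_vt^v\,v=0$ over $\overline{\F}_q$. Hence $v_{i,1},\ldots,v_{i,k}\in\Phi$ for some $i$, and \eqref{rel} gives
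$$k=\lambda(u_i)+\lambda(u_{i+1})\leq2,$$
a contradiction. So $f$ is non-degenerate.

Finally, $\Delta$ is covered by the simplices spanned by the origin and $d$ of the exponents. There are at most $2^{2j(k+1)}$ of them. All exponents are unit vectors, apart from $2j$ vectors of length $\sqrt{k+1}$. Hadamard's inequality gives $d!\,\mathrm{vol}(\Delta)\leq2^{2j(k+1)}(k+1)^j$, and Lemma \ref{lem2} completes the proof. \hfill$\square$

\section{Bilinear forms I}

We keep the notation of the previous section. Implied constants in this section may depend on $k$, but not on $j$.

\subsection{Singular values}

\begin{lemma}\label{lem4}
Let $2\leq H_1,H_2<q/2$ be integers, let $q\nmid D$, and let $j$ be an even integer with $H_2^j\geq q^4$. Let $T$ be the submatrix of $\mathcal U$ whose rows and columns are given by
$$\Big\langle\frac xq\Big\rangle\leq\frac{1}{4H_1},\qquad\Big\langle\frac{Dy}{q}\Big\rangle\leq\frac{1}{4H_2}.$$
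Then its singular values $s_1\geq s_2\geq\ldots$ satisfy $s_i^2\ll i^{-1/j}+H_1^{-1}$.
\end{lemma}

The size of $j$ is dictated by $H_2$ alone. This is what allows one of the variables in Theorem \ref{thm2} to be very close to $q$.

\medskip

\textbf{Proof.} The Fej\'er kernel
$$F_H(\theta)=\Big|\frac1H\sum_{0\leq a<H}e(a\theta)\Big|^2=\sum_{|a|<H}p_H(a)e(a\theta),\qquad p_H(a)=\frac{H-|a|}{H^2},$$
takes values in $[0,1]$ and is at least $1/2$ for $\langle\theta\rangle\leq1/(4H)$. The numbers $p_H(a)$ form a probability distribution with largest mass $p_H(0)=1/H$. Put
$$P=\sum_ap_{H_1}(a)\pi([a]_1),\qquad Q=\sum_bp_{H_2}(b)\pi([Db]_2).$$
Then $P$ and $Q_0=\mathcal U^*Q\,\mathcal U$ are diagonal with entries $F_{H_1}(x/q)$ and $F_{H_2}(Dy/q)$. The matrix $T$, extended by zeros, arises from $P^{1/2}\mathcal UQ_0^{1/2}$ by multiplication on both sides with diagonal matrices of norm at most $\sqrt2$. Writing $\lambda_i$ for the $i$-th largest eigenvalue and using $0\leq Q\leq1$, we obtain
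\begin{equation}\label{weyl}
s_i^2\leq4\lambda_i(Q^{1/2}PQ^{1/2})\leq4\lambda_i(Z)+4H_1^{-1},\qquad Z=Q^{1/2}(P-H_1^{-1})Q^{1/2}.
\end{equation}
We have
\begin{equation}\label{trace}
\tr Z^j=\sum_{a_1,\ldots,a_j\neq0}\ \sum_{b_1,\ldots,b_j}\ \prod_{r=1}^jp_{H_1}(a_r)p_{H_2}(b_r)\,\tr\pi(\gamma_j),
\end{equation}
where $\gamma_r=[a_1]_1[Db_1]_2\cdots[a_r]_1[Db_r]_2$.

We fix the $a_r$, which are non-zero modulo $q$, and regard the $b_r$ as independent random variables. Call $r\in\{1,\ldots,j\}$ bad if the reduced form of $\gamma_r$ does not end in a letter from the second factor. Given $b_1,\ldots,b_{r-1}$, this happens for at most one value of $b_r$, hence with probability at most $1/H_2$. If neither $r$ nor $r-1$ is bad, then $\gamma_r$ is longer than $\gamma_{r-1}$ by $2$. In all other cases the length drops by at most $2$. With $\nu$ bad indices, the length of $\gamma_j$ is therefore at least $2j-8\nu$. Thus $\gamma_j=1$ forces $\nu\geq j/4$, which has probability at most $2^jH_2^{-j/4}\leq2^j/q$.

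The identity has trace $q-1$, and Lemma \ref{lem3} applies to all other terms of \eqref{trace}. It follows that $\tr Z^j\leq2^j+C^j$. Since $Z$ is Hermitian and $j$ is even, we conclude that $\lambda_i(Z)\leq(C+2)i^{-1/j}$, and we insert this into \eqref{weyl}. \hfill$\square$

\subsection{Proof of Theorem \ref{thm2}}
Let $\|\alpha\|=\|\beta\|=1$, and write $M=qe^{-\mu_1}$, $N=qe^{-\mu_2}$. By symmetry we may suppose that $\mu_1\leq\mu_2\leq\LL$. If $\mu_1\leq16\ell$, the claim follows from \eqref{planch}, so we assume $\mu_1>16\ell$. The constant in \eqref{defU} contributes $O(\sqrt{MN}/q)=O(e^{-\mu_1})$ to
$$\sigma=\Big|\sum_{m\leq M}\sum_{n\leq N}\alpha_m\beta_n\,\mathcal U(m,n)\Big|.$$
It therefore suffices to show $\sigma\ll\exp(-\mu_1\mu_2/(700\LL\ell))$.

Let $t=\lfloor\mu_1/(8\ell)\rfloor\geq\mu_1/(16\ell)$. Let $D$ be the product of a uniformly chosen $t$-element subset of the first $\lceil\LL^3\rceil$ primes. These primes are at most $\LL^4$, so $D\leq e^{\mu_1/2}$. An integer $m<q$ has at most $2\LL$ prime factors, so the probability $\varpi_m$ of the event $(m,D)=1$ is at least $1-2t/\LL^2\geq1/2$. The sequence $\alpha$ is the expectation of the sequences $(\alpha_m\delta_{(m,D)=1}/\varpi_m)_m$, each of which has norm at most $2$. Hence we can fix $D$ and a unit vector $\alpha'$, supported on $m\leq M$ with $(m,D)=1$, such that
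\begin{equation}\label{large}
\Big|\sum_{m,n}\alpha'_m\beta_n\,\mathcal U(m,n)\Big|\geq\frac\sigma2.
\end{equation}

We apply Lemma \ref{lem4} with this $D$ and
$$H_i=\lfloor e^{\mu_i/2}/4\rfloor\geq e^{\mu_i/3}\qquad(i=1,2).$$
For $j$ we take the least even integer $\geq12\LL/\mu_2$, so that $H_2^j\geq q^4$ and $j\leq14\LL/\mu_2$.

For $r\mid D$ let $\alpha^{[r]}$ be the vector on $\F_q^\times$ with entry $\alpha'_m$ at $x=rm$, and let $\beta^{[r]}$ have entry $\beta_n$ at $y=\bar rn$. As $rm\leq q/(4H_1)$ and $(D/r)n\leq q/(4H_2)$, these unit vectors are supported on the rows and columns of $T$ respectively. The entry $\mathcal U(x,y)$ depends only on $xy$, so \eqref{large} implies
$$\|T^{\top}\alpha^{[r]}\|\geq\big|(\alpha^{[r]})^{\top}T\beta^{[r]}\big|\geq\sigma/2.$$
Moreover, the integer $rm<q$ determines $r=(rm,D)$. Hence the $R=2^t$ vectors $\alpha^{[r]}$ have disjoint supports and are orthonormal. Ky Fan's maximum principle and Lemma \ref{lem4} now give
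$$\frac{R\sigma^2}{4}\leq\sum_{r\mid D}\|T^{\top}\alpha^{[r]}\|^2\leq\sum_{i\leq R}s_i^2\ll R\big(R^{-1/j}+H_1^{-1}\big).$$
Therefore
$$\sigma^2\ll\exp\Big(-\frac{(\log2)\mu_1\mu_2}{224\LL\ell}\Big)+e^{-\mu_1/3},$$
and the theorem follows since $448/\log2<700$. \hfill$\square$

\section{Bilinear forms II}

We return to the sums $A^{(i)}$ and consider the range in which Theorem \ref{thm2} is not effective.

\begin{lemma}\label{lem5}
Let $i,i'\geq 0$ with $h_i\leq\LL/8$, and let $S$ be one of $A^{(i)}$, $\overline{A^{(i)}}$, $\bar w^2A^{(i)}$. Then
$$\E\,\bar w\,S\,A^{(i')}\ll\LL^{3/2}h_i^2h_{i'}^{1/2}.$$
\end{lemma}

Cauchy's inequality and \eqref{Ai} would give $\LL^3(h_ih_{i'})^{1/2}$, so the lemma gains a factor $(h_i/\LL)^{3/2}$. The proof occupies the rest of this section.

\subsection{A crude fourth moment}
We first show that there is a function $f$ on $\F_q^\times$ with
\begin{equation}\label{rep}
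S=q^{-1/2}\sum_{x\in\F_q^\times}f(x)\chi(x),\qquad\|f\|_4\ll\LL^4e^{h_i}.
\end{equation}
Let $\widehat W_N$ be the Mellin transform of $W_N$. Mellin inversion and the functional equation give
$$\bar w^2A_N=\sum_n\frac{\tau(n)\bar\chi(n)}{\sqrt n}\widetilde W_N\Big(\frac{nN}{q^2}\Big),\qquad\widetilde W_N(y)=\int_{(-1)}\widehat W_N(s)\frac{g(-s)^2}{g(s)^2}y^s\frac{ds}{2\pi i}.$$
The contour may be moved to $\Re s=1/3$, so $\widetilde W_N(y)\ll(1+N/q)^{-B}\min(y^{1/3},y^{-1})$. Consequently each of $A_N$, $\bar A_N$, $\bar w^2A_N$ has the form
$$\sum_{q\nmid n}\frac{\tau(n)z_n}{\sqrt n}\chi(n)^{\pm1},\qquad z_n\ll\frac qN\min\Big(\Big(\frac nq\Big)^{1/3},\frac qn\Big),$$
with $z_n$ independent of $\chi$. We collect the terms with $n^{\pm1}\equiv x$. By H\"older's inequality and $\sum_{n\leq K}\tau(n)^4\ll K(\log2K)^{15}$, the terms $K\leq n<2K$ contribute
$$\ll(q/K)^{1/4}(1+K/q)^{3/4}(\log2K)^4\max_{K\leq n<2K}|z_n|$$
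to $\|f\|_4$. The sum over dyadic $K$ is $O(\LL^4q/N)$. Summing over $N\in\mathcal N_i$ gives \eqref{rep}.

\subsection{Splitting the divisor function}
We use the familiar expansion of $\tau$ into Ramanujan sums $r_c(n)$, cf.\ \cite{Yo}. Let $v$ be a smooth function on $(0,\infty)$ with $v(t)+v(1/t)=1$ and $v(t)=0$ for $t\geq2$. Since $\delta_{d\mid n}=d^{-1}\sum_{c\mid d}r_c(n)$, we have
$$\tau(n)=2\sum_{d\mid n}v\Big(\frac{d}{\sqrt n}\Big)=\sum_c\frac{r_c(n)}{c}u\Big(\frac{c}{\sqrt n}\Big),\qquad u(t)=2\sum_{l\geq1}\frac{v(lt)}{l}.$$
Here $u(t)=0$ for $t\geq2$, and $t^ju^{(j)}(t)\ll_j\log(4/t)$ for $t\leq2$. Put
$$Y=e^{4h_i}\leq q^{1/2}.$$
For each $N$ and $N/2\leq n\leq2N$ we write $\tau(n)=\tau_N^\sharp(n)+\tau_N^\flat(n)$, where the first term contains the moduli $c\leq\sqrt N/Y$ and the second those with $\sqrt N/Y<c\leq3\sqrt N$. This induces decompositions $A_N=A_N^\sharp+A_N^\flat$ and $A^{(i')}=A^\sharp+A^\flat$.

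The dual form of the additive large sieve states that
$$\sum_{n\leq2N}\Big|\sum_{c\leq3\sqrt N}\kappa_cr_c(n)\Big|^2\ll N\sum_cc\,|\kappa_c|^2.$$
We remove the dependence of $u(c/\sqrt n)$ on $n$ by applying the inequality
$$|F(n)|^2\ll\frac1N\int_{N/2}^{2N}\big(|F(y)|^2+N^2|F'(y)|^2\big)\,dy$$
to $F(y)=\sum_cc^{-1}r_c(n)u(c/\sqrt y)$, with $c$ in the relevant range. This gives
\begin{equation}\label{l2}
\sum_{N/2\leq n\leq 2N}|\tau_N^\flat(n)|^2\ll N(\log Y)^3,\qquad\sum_{N/2\leq n\leq 2N}|\tau_N^\sharp(n)|^2\ll N(\log2N)^3.
\end{equation}
Each $n$ occurs in at most two of the $A_N^\flat$, so \eqref{mvt} yields $\E|A^\flat|^2\ll h_{i'}h_i^3$. By Cauchy's inequality and \eqref{Ai} we get
\begin{equation}\label{flat}
\E\,\bar w\,SA^\flat\ll\LL^{3/2}h_i^2h_{i'}^{1/2}.
\end{equation}

\subsection{The major arcs}
Let
$$E_N(x)=\sum_n\frac{\tau_N^\sharp(n)}{\sqrt n}W_N\Big(\frac nN\Big)e\Big(\frac{nx}{q}\Big).$$
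We insert \eqref{rep} and use the complex conjugate of \eqref{orthk} with $k=1$ to obtain
\begin{equation}\label{sharp}
\E\,\bar w\,SA_N^\sharp\ll\frac1q\sum_{x\in\F_q^\times}|f(x)|\Big(|E_N(x)|+|E_N(-x)|+q^{-1/3}(1+N/q)^{-B}\Big).
\end{equation}
The last term accounts for the error in \eqref{orthk} and for the multiples of $q$ in $E_N$. Both are estimated trivially, using $|r_c(n)|\leq(c,n)$ and hence $\tau_N^\sharp(n)\ll\tau(n)(\log2N)^2$.

Opening the Ramanujan sums and applying Poisson summation in $n$, we find
$$E_N(x)\ll\frac{\sqrt N\log2N}{(1+N/q)^B}\sum_{c\leq\sqrt N/Y}\frac1c\sum_{a\,(\mathrm{mod}\,c)}\Big(1+N\Big\langle\frac xq+\frac ac\Big\rangle\Big)^{-2}.$$
The last factor has mean value $O(1/N+1/q)$ over $x$. Thus $\|E_N\|_1\ll\LL Y^{-1}(1+N/q)^{-B}$. Parseval's identity and \eqref{l2} give $\|E_N\|_2\ll\LL^{3/2}(1+N/q)^{-B}$, and therefore
$$\|E_N\|_{4/3}\leq\|E_N\|_1^{1/2}\|E_N\|_2^{1/2}\ll\LL^2Y^{-1/2}(1+N/q)^{-B}.$$
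We apply H\"older's inequality in \eqref{sharp} and sum over $N$. Since $q^{-1/3}\leq Y^{-1/2}$ and $h_i\geq\ell^3$, we obtain
$$\E\,\bar w\,SA^\sharp\ll\LL^3Y^{-1/2}\|f\|_4\ll\LL^7e^{-h_i}\ll1.$$
Together with \eqref{flat} this proves Lemma \ref{lem5}. \hfill$\square$

\section{Proof of Theorem \ref{thm1}}

We treat the three terms of \eqref{basic} in turn.

\subsection{The term $\Sigma_1$}
Let $X=qe^{-h_0}$. We have $A^*=\sum_m\tau(m)\chi(m)m^{-1/2}\Omega(m)$, where $\Omega$ is bounded, vanishes for $m\geq2X$ and equals $1+O((m/q)^{1/3})$ for $m\leq X/2$. By \eqref{afe},
$$\Sigma_1=2\sum_{m,a,b}\frac{\tau(m)\Omega(m)}{\sqrt{mab}}\Big(V\Big(\frac{ab}{q}\Big)+U\Big(\frac{ab}{q},\frac ba\Big)\Big)\E\,\chi(ma)\bar\chi(b).$$
We apply \eqref{orth0}. By \eqref{V} and \eqref{U}, its error term contributes $\ll\LL^3(X/q)^{1/2}\ll1$.

On the diagonal $b=ma$ we may drop the condition $q\nmid a$ at a cost of $O(1)$. For $0<y\leq1$ we have
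$$2\sum_a\frac{V(ya^2)}{a}=2\int_{(1)}g(s)^2\zeta(1+2s)y^{-s}\frac{ds}{2\pi is}=\log\frac1y+O(1).$$
Hence the diagonal terms containing $V$ contribute
$$\sum_m\frac{\tau(m)\Omega(m)}{m}\Big(\log\frac qm+O(1)\Big)=\sum_{m\leq q}\frac{\tau(m)}{m}\log\frac qm+O(\LL^2)=\frac16\LL^3+O(\LL^2).$$
By the second bound in \eqref{U}, those containing $U$ contribute
$$\ll\ell\sum_{m,a}\tau(m)m^{-5/4}a^{-1-2/\LL}\ll\ell\LL.$$

It remains to consider $ma\equiv\pm b$ (mod $q$) with $ma\neq b$. The terms with $ab>q^{11/10}$ contribute $O(1)$. We split the others into $O(\LL^3)$ boxes
$$M\leq m<2M,\qquad N_1\leq a<2N_1,\qquad N_2\leq b<2N_2$$
with $M\leq2X$ and $N_1N_2\leq q^{11/10}$. Put $n=ma$ and $K=MN_1$. As $\sum_{m\mid n}\tau(m)\leq\tau(n)^2$, one box contributes
\begin{equation}\label{box}
\ll\frac{\ell^2}{(1+N_1N_2/q)\sqrt{KN_2}}\sum_{(n,b)}\tau(n)^2,
\end{equation}
where $K\leq n<4K$, $N_2\leq b<2N_2$ and $n=lq\pm b$ with $0<|l|\ll(K+N_2)/q$. Given $l$ and the sign, $n$ lies in an interval of length $O(\min(K,N_2))$. So there are $O(KN_2/q)$ pairs. If $KN_2\leq q^{3/2}$, the divisor bound shows that \eqref{box} is $O(q^{-1/5})$.

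If $KN_2>q^{3/2}$, we use Landreau's inequality \cite{La}
$$\tau(n)^2\ll\sum_{d\mid n,\ d\leq n^{1/10}}\tau(d)^{20},$$
in which $d\leq q^{1/4}$. We claim that there are $O(KN_2/(dq))$ pairs with $d\mid n$. If $K\geq q^{5/4}$, this holds because for each $b$ the number $n$ lies in at most two classes modulo $dq\leq K$. If $K<q^{5/4}$, then $N_2>q^{1/4}$ and $K>q^{2/5}$, so $d\leq\min(K,N_2)$, and the claim follows on fixing $l$ as before. Thus \eqref{box} is
$$\ll\frac{\LL^{O(1)}\sqrt{MN_1N_2}}{q\,(1+N_1N_2/q)}\ll\LL^{O(1)}\Big(\frac Xq\Big)^{1/2}=\LL^{O(1)}e^{-\ell^3/2}.$$
Summing over all boxes, we conclude that
\begin{equation}\label{S1}
\Sigma_1=\frac16\LL^3+O(\LL^2).
\end{equation}

\subsection{The term $\Sigma_2$}
The complex conjugate of $\E\,wA^{(0)}\bar A$ is $\E\,\bar w\overline{A^{(0)}}A$. Lemma \ref{lem5} with $S=A^{(0)}$ and $S=\overline{A^{(0)}}$ therefore gives
\begin{equation}\label{S2}
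\Sigma_2\ll\LL^{3/2}h_0^2\sum_{h_{i'}\leq2\LL}h_{i'}^{1/2}\ll\LL^2\ell^6.
\end{equation}

\subsection{The term $\Sigma_3$}
We have
$$|\Sigma_3|\leq2\sum_{i\leq i'}\big|\E\,w^3\overline{A^{(i)}}\,\overline{A^{(i')}}\big|,$$
and there are $O(\ell^2)$ pairs $(i,i')$.

\emph{Case 1:} $h_ih_{i'}>2\LL\ell^3$. Then $i\geq1$. The polynomial $A^{(i)}$ has length at most $2qe^{-h_i/2}\leq qe^{-h_i/3}$, and its coefficients have $\ell^2$-norm $O(\LL^2)$. The same holds with $i'$ in place of $i$. By \eqref{orthk} and Theorem \ref{thm2} with $k=3$ and $c=\pm1$, this pair contributes
$$\ll\LL^4\exp\Big(-\frac{h_ih_{i'}}{6300\LL\ell}\Big)+q^{-1}\ll\LL^4e^{-\ell^2/3150}+q^{-1}\ll1.$$

\emph{Case 2:} $h_ih_{i'}\leq2\LL\ell^3$. Then $h_i\leq(2\LL\ell^3)^{1/2}\leq\LL/8$. We take complex conjugates and apply Lemma \ref{lem5} with $S=\bar w^2A^{(i)}$. This pair contributes
$$\ll\LL^{3/2}(h_ih_{i'})^{1/2}h_i^{3/2}\ll\LL^{3/2}(\LL\ell^3)^{5/4}.$$

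Altogether we obtain
\begin{equation}\label{S3}
\Sigma_3\ll\LL^{11/4}\ell^6.
\end{equation}

\subsection{Conclusion}
Inserting \eqref{S1}, \eqref{S2} and \eqref{S3} into \eqref{basic}, we arrive at
$$\E\,L(1/2,\chi)^3L(1/2,\bar\chi)=\frac16(\log q)^3+O\big((\log q)^{11/4}(\log\log q)^6\big),$$
which proves Theorem \ref{thm1}. \hfill$\square$

\begin{thebibliography}{BFKMM}

\bibitem[AS]{AS} A. Adolphson, S. Sperber, \emph{Exponential sums and Newton polyhedra: cohomology and estimates}, Ann. of Math. \textbf{130} (1989), 367--406.

\bibitem[BV]{BV} F. Berta, S. zur Verth, \emph{Non-vanishing of central values of $L$-functions with angular restrictions}, arXiv:2601.21642.

\bibitem[BFKMM]{BFKMM} V. Blomer, \'E. Fouvry, E. Kowalski, Ph. Michel, D. Mili\'cevi\'c, \emph{On moments of twisted $L$-functions}, Amer. J. Math. \textbf{139} (2017), 707--768.

\bibitem[BP]{BP} V. Blomer, A. Pascadi, \emph{Bilinear forms with Kloosterman sums via quadratic characters}, arXiv:2607.24311.

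\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[DL]{DL} J. Denef, F. Loeser, \emph{Weights of exponential sums, intersection cohomology, and Newton polyhedra}, Invent. Math. \textbf{106} (1991), 275--294.

\bibitem[DFI]{DFI} W. Duke, J. Friedlander, H. Iwaniec, \emph{Bilinear forms with Kloosterman fractions}, Invent. Math. \textbf{128} (1997), 23--43.

\bibitem[FKM]{FKM} \'E. Fouvry, E. Kowalski, Ph. Michel, \emph{Algebraic trace functions over the primes}, Duke Math. J. \textbf{163} (2014), 1683--1736.

\bibitem[FKMS]{FKMS} \'E. Fouvry, E. Kowalski, Ph. Michel, W. Sawin, \emph{Bilinear forms with trace functions}, arXiv:2511.09459.

\bibitem[HB]{HB} D. R. Heath-Brown, \emph{The fourth power mean of Dirichlet's $L$-functions}, Analysis \textbf{1} (1981), 25--32.

\bibitem[Ho]{Ho} B. Hough, \emph{The angle of large values of $L$-functions}, J. Number Theory \textbf{167} (2016), 353--393.

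\bibitem[KMS]{KMS} E. Kowalski, Ph. Michel, W. Sawin, \emph{Bilinear forms with Kloosterman sums and applications}, Ann. of Math. \textbf{186} (2017), 413--500.

\bibitem[La]{La} B. Landreau, \emph{A new proof of a theorem of van der Corput}, Bull. London Math. Soc. \textbf{21} (1989), 366--368.

\bibitem[LLL]{LLL} J. Li, X. Li, Y. Lin, \emph{Simultaneous non-vanishing of twists of ${\rm GL}_3$ and ${\rm GL}_1$ $L$-functions}, arXiv:2610.10661.

\bibitem[Pa]{Pa} A. Pascadi, \emph{Non-abelian amplification and bilinear forms with Kloosterman sums}, arXiv:2511.08445.

\bibitem[RY]{RY} M. Radziwi{\l}{\l}, L. Yang, \emph{Non-vanishing of twists of ${\rm GL}_4(\mathbb A_{\mathbb Q})$ $L$-functions}, arXiv:2304.09171.

\bibitem[SX]{SX} P. Sarnak, X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. \textbf{64} (1991), 207--227.

\bibitem[Sh]{Sh} I. D. Shkredov, \emph{Modular hyperbolas and bilinear forms of Kloosterman sums}, J. Number Theory \textbf{220} (2021), 182--211.

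\bibitem[Yo]{Yo} M. P. Young, \emph{The fourth moment of Dirichlet $L$-functions}, Ann. of Math. \textbf{173} (2011), 1--50.

\bibitem[Za]{Za} R. Zacharias, \emph{Simultaneous non-vanishing for Dirichlet $L$-functions}, Ann. Inst. Fourier \textbf{69} (2019), 1459--1524.

\end{thebibliography}

\end{document}
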